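# Free functional inequalities without convexity, and a converse to Biane's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth confining potentials on the line satisfy the free logarithmic Sobolev inequality, and which satisfy the free Talagrand inequality for $W_2$. We show that the two optimal free constants are the large-$N$ limits of the log-Sobolev constant and the Gaussian concentration constant of the associated $\beta$-ensemble. This holds for every $\beta>0$, with no convexity assumption and no assumption on the equilibrium measure. It follows that the matrix model with potential $x^4/4+cx^2/2$ satisfies a dimension-free log-Sobolev inequality exactly when $c>-2$, that is, up to its phase transition.

## 1. Introduction

### Setting

Throughout, the potential satisfies

$$V\in C^4(\mathbb R),\qquad \lim_{x\to\pm\infty}V''(x)=\ell_\pm\in(0,\infty],\qquad V''\le C(1+|V'|).\tag{H}$$

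This covers all confining polynomials and all their smooth compactly supported perturbations. The energy

$$E(\mu)=\int V\,d\mu-\iint\log|x-y|\,d\mu\,d\mu$$

has a unique minimizer $\mu_V$, with compact support $S$. Put $E_*=E(\mu_V)$ and $\mathcal E=E-E_*$. The minimizer is characterized by the Euler–Lagrange conditions [ST]: for a suitable constant, the effective potential

$$U(x)=V(x)-2\int\log|x-y|\,\mu_V(dy)-\text{const}$$

is nonnegative and vanishes on $S$.

Let $H\mu(x)=\mathrm{p.v.}\int\frac{2}{x-y}\mu(dy)$. The relative free Fisher information is $I(\mu)=\int(V'-H\mu)^2d\mu$ if $\mu$ has a density in $L^3$, and $+\infty$ otherwise. Call $\mu$ *stationary* if $I(\mu)=0$. Let $\lambda_{LS},\lambda_T\ge0$ be the largest constants such that, for all $\mu$ of finite energy,

$$2\lambda_{LS}\,\mathcal E(\mu)\le I(\mu),\qquad \frac{\lambda_T}{2}W_2^2(\mu,\mu_V)\le\mathcal E(\mu).$$

These are the free log-Sobolev and free Talagrand inequalities.

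For fixed $\beta>0$, the $\beta$-ensemble is the probability measure

$$P_N(dx)\propto\prod_{i<j}|x_i-x_j|^\beta\, e^{-\frac{\beta N}{2}\sum_iV(x_i)}dx\quad\text{on }\mathcal C_N=\{x_1<\dots<x_N\}.$$

Let $\lambda_N$ and $\tau_N$ be the largest constants such that

$$\lambda_N\operatorname{Ent}_{P_N}(f^2)\le\frac4{\beta N}\int|\nabla f|^2dP_N,\qquad \tau_N\log\int e^{F-\int F\,dP_N}dP_N\le\frac{\operatorname{Lip}(F)^2}{\beta N}$$

for all bounded Lipschitz $f$ and all Lipschitz $F$. For $V=x^2/2$, all four constants equal $1$.

### Previous results

If $V''\ge\lambda>0$, all four constants are at least $\lambda$. For $\lambda_N$ and $\tau_N$ this follows from the Bakry–Émery criterion [AGZ, CL]. Biane [Bi] deduced the free log-Sobolev inequality by letting $N\to\infty$. The free Talagrand inequality is due to Biane–Voiculescu [BV] and Hiai–Petz–Ueda [HPU]. Ledoux and Popescu [LP] gave direct proofs.

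Popescu [Po] asks what remains of these inequalities without convexity. The best results I know are the following.

- Maïda–Maurel-Segala [MM] and Popescu [Po] proved a transport inequality for general $V$ in the weaker distance $W_1$. In [MM] it gives concentration of the empirical measure above the scale $\sqrt{\log N/N}$.
- A second stationary measure rules out the free log-Sobolev inequality [BS, Bi].
- For $V=x^4/4+cx^2/2$ with $-2\le c<0$, Donati-Martin, Groux and Maïda [DGM] proved convergence of the free Fokker–Planck equation, without a rate. Mustapha [Mu] obtained exponential rates under moment conditions. These hold for $c>-1/\sqrt6$ with symmetric data, for $c>-1/(4\sqrt{17})$ with fixed centre of mass, and for $|c|$ up to about $10^{-9}$ otherwise.
- For one-cut ensembles, Bourgade, Erdős and Yau [BEY] proved rigidity by comparison with a convexified measure. The log-Sobolev inequality there concerns the modified measure.

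For mean-field systems at diffusive temperature, Delgadino, Gvalani, Pavliotis and Smith [DGPS] conjectured that the particle log-Sobolev constants converge to the mean-field one. Following [BBD], Monmarché [Mo] proved that positivity transfers for a class of regular interactions, without equality of the constants. In fixed dimension, the corresponding low-temperature limit is a theorem of Chewi and Stromme [CS]. These results do not cover $P_N$.

### New results

Consider two conditions on $V$.

**(R)** $S=[a,b]$ is an interval, the density of $\mu_V$ is $h(x)\sqrt{(x-a)(b-x)}$ with $h$ continuous and positive on $[a,b]$, and $U>0$ off $S$.

**(L)** Condition (R) holds, $U'\ne0$ off $S$, and $\mu_V$ is the only stationary measure.

Condition (R) is the usual "one-cut regular" condition of random matrix theory.

**Theorem 1.** *$\lambda_T>0$ if and only if (R) holds, and $\lambda_{LS}>0$ if and only if (L) holds.*

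**Theorem 2.** *For every $V$ satisfying (H) and every $\beta>0$,*

$$\lim_{N\to\infty}\lambda_N=\lambda_{LS},\qquad\lim_{N\to\infty}\tau_N=\lambda_T.$$

The first limit reverses Biane's argument with no loss in the constant. The second is a free counterpart of Gozlan's characterization of Talagrand's inequality by concentration [Go].

**Theorem 3.** *Let $\mathbb P_N\propto e^{-\frac{\beta N}2\operatorname{Tr}V(M)}dM$ on real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices, with the Hilbert–Schmidt norm.*

1. *Condition (L) holds if and only if there is $C$ such that $\operatorname{Ent}(f^2)\le\frac CN\mathbb E|\nabla f|^2$ for all large $N$ and all bounded Lipschitz $f$.*
2. *Condition (R) holds if and only if there is $C$ such that $\log\mathbb Ee^{F-\mathbb EF}\le\frac CN\operatorname{Lip}(F)^2$ for all large $N$ and all Lipschitz $F$.*

The functions here need not be invariant under conjugation.

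**Corollary 4.** *For $V=x^4/4+cx^2/2$, condition (L) holds if $c>-2$, and condition (R) fails if $c\le-2$.*

Along the free Fokker–Planck equation $\partial_t\mu=\partial_x(\mu(V'-H\mu))$ one has $\frac d{dt}\mathcal E=-I$ [BS]. So for every $c>-2$, solutions obeying this identity satisfy $\mathcal E(\mu_t)\le e^{-2\lambda_{LS}t}\mathcal E(\mu_0)$ and converge exponentially in $W_2$.

Conditions (R) and (L) are different. Adding a large nonnegative bump supported in $(3,4)$ to $x^2/2$ preserves (R) but creates a critical point of $U$.

### Method

Under (R), Popescu's local transport inequality makes the Wasserstein Hessian of $E$ at $\mu_V$ coercive. After a modification away from $S$, the $N$-particle energy is then uniformly convex on a $W_2$-ball of fixed radius (Section 5).

Outside that ball, the usual low-temperature Lyapunov argument fails, because the Laplacian of the singular energy is not of lower order. We integrate by parts against the proximal gradient instead, and then glue the two regions without losing the constant (Section 8).

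Changes of variables in $\beta$-ensembles were used in [Sh, BFG]. The near/far division follows [CS], and the Gaussian splitting of entropy is in the spirit of [BB].

## 2. Preliminaries

The constants $c,C>0$ do not depend on $N$. Terms $o(\cdot)$ refer to $N\to\infty$ unless stated otherwise, and are uniform in configurations and test functions. Write $\xi[x,y]=\frac{\xi(x)-\xi(y)}{x-y}$, with $\xi[x,x]=\xi'(x)$. Put $\ell=\min\ell_\pm$ and fix $K>0$ with $V''\ge-K$. Assumption (H) gives

$$V\ge cx^2-C,\qquad|V'|\le C(1+|V|),\tag{2.1}$$

$$\lim_{x\to\pm\infty}\frac{V'^2}{2V}=\ell_\pm,\qquad|V'[x,y]|\le C(1+|V'(x)|+|V'(y)|).\tag{2.2}$$

Also $U''\to\ell_\pm$ at $\pm\infty$.

Give $\mathbb R^N$ the inner product $\langle x,y\rangle=\frac1N\sum x_iy_i$, with norm $\|\cdot\|$ and gradient $D=N\nabla$. Until Section 9, Hessian bounds and Lipschitz constants on $\mathbb R^N$ refer to this norm. If $\mu_x$ is the empirical measure of $x$, then $\|x-y\|=W_2(\mu_x,\mu_y)$ on $\mathcal C_N$. Put

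$$\Theta=\frac{\beta N^2}2,\qquad\mathcal E_N(x)=\int V\,d\mu_x-\frac1{N^2}\sum_{i\ne j}\log|x_i-x_j|-E_*.$$

Then $P_N=Z_N^{-1}e^{-\Theta\mathcal E_N}dx$, and $\operatorname{Hess}\mathcal E_N\ge-K$ on $\mathcal C_N$. Set

$$\mathcal D_A(f)=\frac2\Theta\int_A\|Df\|^2dP_N,\qquad\mathcal D=\mathcal D_{\mathcal C_N}.$$

Thus $\lambda_N$ is the best constant in $\lambda_N\operatorname{Ent}(f^2)\le\mathcal D(f)$. Likewise $\tau_N$ is the best constant such that every $1$-Lipschitz function is sub-Gaussian with variance parameter $1/(\tau_N\Theta)$.

We use the following known results.

- **Bakry–Émery** [BGL, BL]. If $\operatorname{Hess}\Psi\ge\kappa>0$ on an open convex set, the probability measure proportional to $e^{-\Psi}$ on that set satisfies $\operatorname{Ent}(f^2)\le\frac2\kappa\int\|Df\|^2$. Its $1$-Lipschitz functions are sub-Gaussian with variance parameter $1/\kappa$.
- **Entropy inequality.** $\int\psi f^2\le\operatorname{Ent}(f^2)+\int f^2\cdot\log\int e^\psi$.
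- **No outliers** [BG, Proposition 2.1]. Suppose a continuous potential of at least quadratic growth has $S=[a,b]$ and $U>0$ off $S$. Then for each $r>0$, all particles lie in $[a-r,b+r]$ with probability tending to $1$.
- **Local transport** [Po]. Let $\mathcal H(\mu,\nu)=-\iint\log|x-y|\,d(\mu-\nu)\,d(\mu-\nu)$. For measures of finite energy on a fixed compact interval containing $S$,

$$\mathcal E(\mu)=\int U\,d\mu+\mathcal H(\mu,\mu_V),\qquad\mathcal H(\mu,\nu)\ge c\,W_1^2(\mu,\nu).\tag{2.3}$$

The next two lemmas collect standard facts; see [AGZ, §2.6], [MS, Chapter 8] and [LP]. The first applies to any $C^1$ potential satisfying (2.1).

**Lemma 2.1.**

(a) *$\mathcal E_N(x)\ge\frac12\int|V|d\mu_x-C$, and similarly for $\mathcal E$. If $\mu_{x^N}\to\mu$ weakly, then $\liminf\mathcal E_N(x^N)\ge\mathcal E(\mu)$. In particular $\inf\mathcal E_N\ge-o(1)$.*

(b) *If $\mathcal E(\mu)<\infty$, there are $x^N\in\mathcal C_N$ with coordinates in $\operatorname{supp}\mu$ such that $W_2(\mu_{x^N},\mu)\to0$ and $\mathcal E_N(x^N)\to\mathcal E(\mu)$.*

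(c) *If $\mathcal E_N(x^N)\to0$, then $W_2(\mu_{x^N},\mu_V)\to0$.*

(d) *The simplex $\Delta_N=\{0<z_1<\dots<z_N<1/N\}$ has volume $e^{-o(\Theta)}$. For $p\in\mathcal C_N$ and $z\in\Delta_N$,*

$$\mathcal E_N(p+z)\le\mathcal E_N(p)+\tfrac CN(1+|\mathcal E_N(p)|).$$

(e) *If $\Psi\ge\mathcal E_N$ and $N$ is large, then $\int_Ae^{-\Theta\Psi}dx\le C^Ne^{-(\Theta-N)\inf_A\Psi}$. Moreover $\log Z_N=o(\Theta)$.*

*Proof.* For (a), use $\log|x-y|\le\log(1+|x|)+\log(1+|y|)$, and truncate from above the kernel $\frac12(V(x)+V(y))-\log|x-y|$.

For (b), order an i.i.d. sample from $\mu$ and use the strong law for U-statistics.

In (c), part (a) gives weak convergence to $\mu_V$. Applying (a) to $V-cx^2$ with $c$ small gives $\limsup\|x^N\|^2\le\int x^2d\mu_V$, hence convergence in $W_2$.

For (d), adding $z$ increases every gap, and (2.1) controls the change in $V$.

For (e), part (a) gives $\int e^{-N\mathcal E_N}dx\le C^N$. This proves the first claim and the upper bound on $Z_N$. The lower bound follows from (b) and (d). ∎

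Fix a sequence $\gamma=\gamma^N$ as in (b) for $\mu_V$. By (c) and (e), for each $r>0$ and all large $N$,

$$P_N(\|x-\gamma\|\ge r)\le e^{-c(r)\Theta},\qquad c(r)>0.\tag{2.4}$$

**Lemma 2.2.** *Let $\Phi(\mu)=\sup_{\xi\in C_c^1}\{2\iint\xi[x,y]\,d\mu\,d\mu-\int\xi^2d\mu\}$.*

(a) *$\Phi(\mu)<\infty$ if and only if $\mu$ has a density in $L^3$. In that case $\Phi(\mu)=\int(H\mu)^2d\mu$, and for bounded Lipschitz $\xi$,*

$$\int\xi\,H\mu\,d\mu=\iint\xi[x,y]\,d\mu\,d\mu.\tag{2.5}$$

*If $I(\mu)<\infty$, then $\mathcal E(\mu)<\infty$, and (2.5) also holds for $\xi=x$ and $\xi=V'$.*

(b) *Suppose $\mathcal E(\mu)<\infty$ and $\big|\frac d{dt}E((\mathrm{id}+t\xi)_\#\mu)|_{t=0}\big|\le s\|\xi\|_{L^2(\mu)}$ for all $\xi\in C_c^1$. Then $I(\mu)\le s^2$. In particular $\mu_V$ is stationary.*

(c) *If $I(\mu)<\infty$, then $\mathcal E(\nu)\ge\mathcal E(\mu)-\sqrt{I(\mu)}\,W_2(\mu,\nu)-\frac K2W_2^2(\mu,\nu)$.*

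(d) *A stationary measure $\mu$ has compact support. With $q=q_\mu=4\int V'[\cdot,y]\,\mu(dy)-V'^2\in C^2$, its density $\rho$ satisfies, almost everywhere,*

$$4\pi^2\rho^2=q_+,\qquad(V'-H\mu)^2=q_-.\tag{2.6}$$

*Proof.* (a) For an $L^3$ density, the truncated Hilbert transforms converge in $L^3$. Symmetrization gives (2.5), and the formula for $\Phi$ follows.

Conversely, let $\Phi(\mu)<\infty$. Then (2.5) holds on $C_c^1$ with some $J\in L^2(\mu)$ in place of $H\mu$. By cutoff it extends to $\xi=(z-x)^{-1}$. Hence the Cauchy transform $G$ of $\mu$ satisfies

$$G(z)^2=\int\frac{J(y)}{z-y}\,\mu(dy).\tag{2.7}$$

Write $G(\cdot+i\eta)=u_\eta-i\pi\rho_\eta$. The imaginary part of (2.7) says that $2u_\eta\rho_\eta$ is the Poisson integral of $J\mu$. By Cauchy–Schwarz, $4\int u_\eta^2\rho_\eta\le\int J^2d\mu$. Since $\int G(x+i\eta)^3dx=0$, we also have $\pi^2\int\rho_\eta^3=3\int u_\eta^2\rho_\eta$. So $\rho_\eta$ is bounded in $L^3$, and $\mu$ has an $L^3$ density.

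If $I(\mu)<\infty$, then $V'\in L^2(\mu)$. The last claims follow from (2.2) and dominated convergence.

(b) The derivative equals $\int V'\xi\,d\mu-\iint\xi[x,y]\,d\mu\,d\mu$. Take $\xi=\chi V'$, with a cutoff satisfying $0\le\chi\le1$ and $|\chi'|\le1$. By (2.2),

$$\int\xi^2d\mu\le\int V'\xi\,d\mu\le s\|\xi\|_{L^2(\mu)}+C\Big(1+\int|V'|d\mu\Big).$$

The last integral is finite by (2.1). Thus $V'\in L^2(\mu)$, so $\Phi(\mu)<\infty$. The derivative therefore equals $\int(V'-H\mu)\xi\,d\mu$, which proves the claim.

(c) Assume $\mathcal E(\nu)<\infty$, and let $R$ be the monotone map from $\mu$ to $\nu$. Approximate $R$ in $L^2(\mu)$ by bounded nondecreasing Lipschitz functions. Then (2.5) and Fatou's lemma give $\iint R[x,y]\,d\mu\,d\mu\le\int R\,H\mu\,d\mu$. Using $-\log t\ge1-t$ and $\int xH\mu\,d\mu=1$, we obtain

$$E(\nu)-E(\mu)\ge\int(V'-H\mu)(R-x)\,d\mu-\frac K2\int(R-x)^2d\mu.$$

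(d) In (2.7) take $J=V'$ and let $z\to x+i0$. This gives $(H\mu-V'-2\pi i\rho)^2=-q$. Since $q$ is real, (2.6) follows. By (2.2), $q<0$ near infinity. So $\mu$ has compact support, and then $q\in C^2$. ∎

## 3. From particles to the free inequalities

This is the direction of [Bi, HPU].

**Proposition 3.1.** *$\limsup\lambda_N\le\lambda_{LS}$ and $\limsup\tau_N\le\lambda_T$.*

*Proof.* Let $I(\mu)<\infty$ and $s>\sqrt{I(\mu)}$. Put

$$w(x)=W_2(\mu_x,\mu),\qquad\psi(t)=\min\{st+Kt^2/2,\ \mathcal E(\mu)+1\},\qquad f^2=e^{-\Theta\psi(w)}.$$

Lemmas 2.1(a) and 2.2(c), with the weak lower semicontinuity of $W_2$, show that for $r\ge0$,

$$\liminf_N\inf_{w\ge r}\big(\mathcal E_N+\psi(w)\big)\ge\mathcal E(\mu)+\min\{1,(s-\sqrt{I(\mu)})r\}.$$

Combine this with Lemma 2.1(b), (d) and (e). We get $\log\int f^2dP_N=-\Theta(\mathcal E(\mu)+o(1))$, and $w\to0$ in probability under the normalized measure $f^2P_N$. Since $w$ is $1$-Lipschitz,

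$$\frac{\operatorname{Ent}(f^2)}{\int f^2dP_N}=\Theta(\mathcal E(\mu)+o(1)),\qquad\frac{\mathcal D(f)}{\int f^2dP_N}\le\frac\Theta2(s^2+o(1)).$$

Letting $s\downarrow\sqrt{I(\mu)}$ proves the first claim.

Now suppose $\tau_N\ge\tau>0$ along a subsequence. The function $\|x-\gamma\|$ concentrates around its mean, so that mean tends to $0$ by (2.4). Hence

$$P_N(\|x-\gamma\|\ge r)\le e^{-\Theta(\tau r^2/2-o(1))}.$$

If $r<W_2(\mu,\mu_V)$, Lemma 2.1(b), (d) and (e) bound this probability below by $e^{-\Theta(\mathcal E(\mu)+o(1))}$. Thus $\lambda_T\ge\tau$. ∎

## 4. Necessary conditions

Write $d(x)=\operatorname{dist}(x,S)$. For $v\in L^2(\mu_V)$ define

$$Q(v)=\int V''v^2d\mu_V+\iint v[x,y]^2d\mu_V\,d\mu_V\in(-\infty,\infty].$$

Let $\lambda_Q$ be the infimum of $Q(v)/\int v^2d\mu_V$ over nonzero polynomials. For a polynomial $v$, the map $\mathrm{id}+tv$ is increasing on $S$ when $t$ is small. So $\mu_t=(\mathrm{id}+tv)_\#\mu_V$ satisfies

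$$\mathcal E(\mu_t)=\tfrac{t^2}2Q(v)+O(t^3),\qquad W_p(\mu_t,\mu_V)=|t|\,\|v\|_{L^p(\mu_V)}.\tag{4.1}$$

**Proposition 4.1.**

(a) *If $\lambda_T>0$, then (R) holds, $U\ge\frac{\lambda_T}2d^2$, and $\lambda_T\le\min(\lambda_Q,\ell)$.*

(b) *$\lambda_{LS}\le\lambda_T$, and $U'^2\ge2\lambda_{LS}U$ off $S$. Consequently $\lambda_{LS}>0$ implies (L).*

*Proof.* (a) The bound $\lambda_T\le\lambda_Q$ follows from (4.1). For a compactly supported probability measure $\sigma$ of finite energy, put $\mu_\epsilon=(1-\epsilon)\mu_V+\epsilon\sigma$. By (2.3),

$$\mathcal E(\mu_\epsilon)=\epsilon\int U\,d\sigma+O(\epsilon^2).\tag{4.2}$$

Also $W_2^2(\mu_\epsilon,\mu_V)\ge\epsilon\int d^2\,d\sigma$. Hence $U\ge\frac{\lambda_T}2d^2$, which implies $\lambda_T\le\ell$.

Let $a=\min S$ and $b=\max S$. Take for $\sigma$ the measure $\mu_V$ conditioned on $(\frac{a+b}2,\infty)$. The difference of distribution functions $g=F_{\mu_V}-F_\sigma$ is continuous, and positive on $(a,b)$. By (4.2), $W:=W_2(\mu_\epsilon,\mu_V)\le C\epsilon$. For $\xi\in C_c^1$, Taylor expansion of a primitive of $\xi$ along an optimal coupling gives

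$$\epsilon\Big|\int\xi g\,dx\Big|\le\|\xi\|_{L^2(\mu_V)}W+\tfrac12\|\xi'\|_\infty W^2.$$

Thus $|\int\xi g\,dx|\le C\|\xi\|_{L^2(\mu_V)}$. It follows that $g=u\rho$ with $u\in L^2(\mu_V)$, where $\rho$ is the density of $\mu_V$. Therefore $\rho>0$ almost everywhere on $(a,b)$, and $1/\rho$ is locally integrable there.

By (2.6), $q\ge0$ on $(a,b)$. At an interior zero $x_0$ of $q\in C^2$ we would have $\rho=O(|x-x_0|)$, contradicting local integrability. So $q>0$ on $(a,b)$, while $q\le0$ outside.

If $q'(b)=0$, these signs force $q''(b)=0$. Then $U'^2=-q$ gives $U=o((x-b)^2)$ as $x\downarrow b$, contradicting $U\ge\frac{\lambda_T}2d^2$. The same holds at $a$. Both zeros are therefore simple, and (R) follows.

(b) We prove the Otto–Villani implication [OV] by Ekeland's principle. Let $\mathcal E(\mu)<\infty$ and $0<k<\sqrt{\lambda_{LS}/2}$. The function $\sqrt{\mathcal E}$ is lower semicontinuous on the complete Wasserstein space. So there is $\nu$ with

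$$\sqrt{\mathcal E(\nu)}+kW_2(\mu,\nu)\le\sqrt{\mathcal E(\mu)},\qquad\sqrt{\mathcal E(\cdot)}\ge\sqrt{\mathcal E(\nu)}-kW_2(\nu,\cdot).$$

Lemma 2.2(b) gives $I(\nu)\le4k^2\mathcal E(\nu)$. Since $4k^2<2\lambda_{LS}$, this forces $\nu=\mu_V$. Hence $\lambda_T\ge2k^2$, and so $\lambda_T\ge\lambda_{LS}$.

Finally, let $\sigma$ have a smooth density compactly supported off $S$. Then $I(\mu_\epsilon)=\epsilon\int U'^2d\sigma+O(\epsilon^2)$. Comparison with (4.2) gives $U'^2\ge2\lambda_{LS}U$. ∎

## 5. Convexity near equilibrium

Assume (R) in this section. Then $U'\to0$ and $U''\to+\infty$ as $x$ approaches $S$ from outside. This follows from (2.6) and the formula $U''=V''+2\int(x-y)^{-2}\mu_V(dy)$.

Put $k_\eta(t)=\min(t^{-2},\eta^{-2})$. For small $\eta$, the square-root form of the density gives

$$\int k_\eta(y-z)\,\mu_V(dz)\ge c\,\eta^{-1/2}\qquad\text{whenever }d(y)\le\eta.\tag{5.1}$$

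**Lemma 5.1.** *$\lambda_Q>0$, and $Q(v)\ge\lambda_Q\int v^2d\mu_V$ for every $v\in L^2(\mu_V)$.*

*Proof.* For a polynomial $v$, (2.3) and (4.1) give $Q(v)\ge c\|v\|_{L^1(\mu_V)}^2$. On the other hand, replace $(x-y)^{-2}$ by $k_\eta(x-y)$ in $Q$ and expand the square. For a fixed small $\eta$, (5.1) gives

$$Q(v)\ge\|v\|_{L^2(\mu_V)}^2-2\eta^{-2}\|v\|_{L^1(\mu_V)}^2.$$

The two bounds together give $\lambda_Q>0$.

Let $\alpha$ be the semicircle law on $[a,b]$, whose density is comparable to that of $\mu_V$. It remains to show that polynomials are dense in the Hilbert space of all $v$ with $\int v^2d\alpha+\iint v[x,y]^2d\alpha\,d\alpha<\infty$.

By symmetrization, the inner product of such a $v$ with a polynomial $p$ is $\int v\,(p+\mathcal Np)\,d\alpha$, where

$$\mathcal Np(x)=2\,\mathrm{p.v.}\!\int\frac{p[x,y]}{x-y}\,\alpha(dy)=p'(x)H\alpha(x)+2\int\frac{p[x,y]-p'(x)}{x-y}\,\alpha(dy).$$

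The principal value converges uniformly because $\alpha$ has a Hölder density. Since $H\alpha$ is affine on $[a,b]$, the operator $1+\mathcal N$ preserves the polynomials of degree at most $n$. It is positive definite on that space, hence onto. So a function orthogonal to all polynomials in the Hilbert space is orthogonal to them in $L^2(\alpha)$, and vanishes. ∎

Maps of $\mathbb R$ act on configurations coordinatewise.

**Proposition 5.2.** *Let $\tilde V\in C^2$ agree with $V$ near $S$. Put $\tilde U=U+\tilde V-V$ and $\tilde{\mathcal E}_N(x)=\mathcal E_N(x)+\int(\tilde V-V)d\mu_x$. Let $T$ be an increasing $C^4$ diffeomorphism of $\mathbb R$, equal to the identity near $S$, with $T'=1$ near infinity. Suppose that*

$$0<\lambda\le\lambda_Q,\qquad(\tilde U\circ T)''\ge\lambda\ \text{ off }S.$$

*Then for each $\lambda'<\lambda$ there is $\delta>0$ such that, for large $N$,*

$$\operatorname{Hess}(\tilde{\mathcal E}_N\circ T)\ge\lambda'\quad\text{on }\{y\in\mathcal C_N:\|y-\gamma\|<\delta\}.$$

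*Proof.* Otherwise, along a sequence $N\to\infty$, there are $y^N$ with $\nu_N:=\mu_{y^N}\to\mu_V$ and unit vectors $v_N$ on which the Hessian at $y^N$ takes a value $Q_N<\lambda'$. View $v_N$ as a unit vector of $L^2(\nu_N)$.

The signed measures $v_N\nu_N$ are bounded and tight. Along a subsequence they converge weakly, and by Cauchy–Schwarz the limit is $v\mu_V$ with $v\in L^2(\mu_V)$. For every continuous $\phi\ge0$,

$$\liminf\int\phi v_N^2d\nu_N\ge\int\phi v^2d\mu_V.\tag{5.2}$$

To see this, use $v_N^2\ge2\xi v_N-\xi^2$ with $\xi\in C_c$ and optimize over $\xi$.

The function $L(y,z)=\log T[y,z]$ has bounded derivatives up to order three and vanishes near $S\times S$. We have

$$Q_N=\int(\tilde V\circ T)''v_N^2d\nu_N+\frac1{N^2}\sum_{i\ne j}\Big[\frac{(v_i-v_j)^2}{(y_i-y_j)^2}-2L_{11}(y_i,y_j)v_i^2-2L_{12}(y_i,y_j)v_iv_j\Big].$$

Replace the singular kernel by $k_\eta$ and restore the diagonal terms. This gives

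$$Q_N\ge\int m_{\nu_N}v_N^2d\nu_N-2\iint\big(k_\eta(y-z)+L_{12}(y,z)\big)v_N(y)v_N(z)\,d\nu_Nd\nu_N-\frac CN,$$

where

$$m_\nu(y)=(\tilde V\circ T)''(y)+2\int\big(k_\eta(y-z)-L_{11}(y,z)\big)\nu(dz).$$

For fixed $\eta$, the integrands here are uniformly bounded and Lipschitz in $z$. Hence $m_{\nu_N}-m_{\mu_V}\to0$ uniformly on $\mathbb R$.

If $d(y)\ge\eta$, then $m_{\mu_V}(y)=(\tilde U\circ T)''(y)\ge\lambda$. If $d(y)\le\eta$ and $\eta$ is small, then $m_{\mu_V}(y)\ge\lambda$ by (5.1). So (5.2) applies with $\phi=m_{\mu_V}-\lambda$. The double integral converges, and we obtain

$$\liminf Q_N-\lambda\ge\int(V''-\lambda)v^2d\mu_V+\iint k_\eta(y-z)(v(y)-v(z))^2d\mu_Vd\mu_V.$$

As $\eta\downarrow0$, the right side increases to $Q(v)-\lambda\int v^2d\mu_V$. This is nonnegative by Lemma 5.1, contradicting $Q_N<\lambda'$. ∎

For concentration we will lower the potential and take $T=\mathrm{id}$. For the log-Sobolev inequality we keep the potential and use the following contraction.

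**Lemma 5.3.** *Suppose $U'^2\ge2\lambda U$ off $S$, and let $0<\lambda'<\lambda$. There is a map $T$ as in Proposition 5.2 with $T'\le1$ and $(U\circ T)''\ge\lambda'$ off $S$.*

*Proof.* Work on $(b,\infty)$, where $U'>0$; the other side is symmetric. The hypothesis implies $\lambda\le\ell$. The function $k=U'^2-2\lambda'U$ is positive, tends to $0$ at $b$, and tends to $\infty$ at infinity. Its derivative $2U'(U''-\lambda')$ is positive near both ends.

There is therefore a positive nondecreasing $C^3$ function $\tilde k\le k$ equal to $k$ near both ends: level $k$ off at a small height, and rejoin it far to the right. Put

$$w=\frac{\sqrt{\tilde k+2\lambda'U}}{|U'|}\ \text{ off }S,\qquad w=1\ \text{ on }S.$$

Then $0<w\le1$, and $w=1$ near $S$ and near infinity. Solve $T'=w\circ T$ with $T(a)=a$. Off $S$,

$$(U\circ T)''\circ T^{-1}=w(wU')'=\frac{(\tilde k+2\lambda'U)'}{2U'}\ge\lambda'.\qquad∎$$

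## 6. Transport and concentration

Assume (R), and let $\lambda$ satisfy

$$0<\lambda\le\lambda_Q,\qquad U\ge\tfrac\lambda2d^2.\tag{6.1}$$

Some such $\lambda$ exists, by Lemma 5.1 and the behaviour of $U$ at the edges and at infinity. Fix $0<\lambda_2<\lambda_1<\lambda$.

**Step 1: lowering the potential.** Choose $r_0$ with $U''\ge\lambda_1$ on $(b,b+r_0]$. For $2r<r_0$, let $0\le\chi\le1$ be continuous, equal to $1$ on $[b,b+r]$ and $0$ beyond $b+2r$. Set $\tilde U=U$ on $[b,b+r]$, and extend it by

$$\tilde U''=\lambda_1+\chi\,(U''-\lambda_1).$$

Then $\tilde U\le U$ on $[b,b+r_0]$. Also $\tilde U\le\frac{\lambda_1}2d^2+U'(b+2r)\,d$. For small $r$ this is at most $\frac\lambda2d^2$ wherever $d\ge r_0$. Do the same to the left of $a$, and put $\tilde U=0$ on $S$.

Thus $0<\tilde U\le U$ and $\tilde U''\ge\lambda_1$ off $S$. The potential $\tilde V=V+\tilde U-U$ satisfies (2.1). By the Euler–Lagrange conditions, it has the same minimizer and minimal energy as $V$. Proposition 5.2 gives a ball $B=\{x\in\mathcal C_N:\|x-\gamma\|<\delta\}$ on which $\operatorname{Hess}\tilde{\mathcal E}_N\ge\lambda_2$.

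**Step 2: (R) implies $\lambda_T>0$.** For $x\in B$, convexity and $\tilde{\mathcal E}_N\le\mathcal E_N$ give

$$-o(1)\le\tilde{\mathcal E}_N\Big(\frac{x+\gamma}2\Big)\le\frac12\mathcal E_N(x)+o(1)-\frac{\lambda_2}8\|x-\gamma\|^2.$$

By Lemma 2.1(b), $\mathcal E(\mu)\ge\frac{\lambda_2}4W_2^2(\mu,\mu_V)$ whenever $W_2(\mu,\mu_V)<\delta$. On the remaining measures, $\mathcal E$ has a positive lower bound by Lemma 2.1(b) and (c), and $\mathcal E\ge cW_2^2-C$ by Lemma 2.1(a). Hence $\lambda_T>0$. With Proposition 4.1, this proves the first half of Theorem 1.

**Step 3: the far region.** By Proposition 4.1 we may now take $\lambda=\lambda_T$ in (6.1). We claim that

$$\mathcal E_N(x)-\tfrac{\lambda_1}2\|x-\gamma\|^2\ge-o(1).\tag{6.2}$$

The left side is the discrete energy of the potential $V-\lambda_1x^2/2$, plus $\lambda_1\langle x,\gamma\rangle$, plus a convergent constant. That potential satisfies (2.1), since $\lambda_1<\ell$.

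Along any sequence on which the left side is bounded above, $\|x\|$ is therefore bounded. Pass to a subsequence along which $\mu_x\to\mu$ weakly. The quantile functions of $\mu_x$ converge weakly in $L^2(0,1)$, and those of $\mu_\gamma$ converge strongly. By Lemma 2.1(a), the lower limit is at least $\mathcal E(\mu)-\frac{\lambda_1}2W_2^2(\mu,\mu_V)\ge0$. This proves (6.2).

**Step 4: Laplace transforms.** Let $\tilde P$ be the ensemble of $\tilde V$ conditioned on $B$. Since $\tilde V=V$ near $S$, the no-outlier theorem for $\tilde V$ gives $\int e^{-\Theta\tilde{\mathcal E}_N}dx\le(1+o(1))Z_N$. Together with $\tilde{\mathcal E}_N\le\mathcal E_N$, this yields $P_N\le(1+o(1))\tilde P$ on $B$.

Let $F$ be $1$-Lipschitz and put $G=\sqrt\Theta\,(F-\int F\,d\tilde P)$. By Bakry–Émery,

$$\int_Be^{tG}dP_N\le(1+o(1))\,e^{t^2/(2\lambda_2)}.$$

By (2.4) for $\tilde V$, we have $\int\|x-\gamma\|\,d\tilde P\to0$. So off $B$, $G^2\le(1+o(1))\Theta\|x-\gamma\|^2$. Using $tG\le\frac{t^2}{2\lambda_2}+\frac{\lambda_2}2G^2$ and (6.2),

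$$\int_{B^c}e^{tG}dP_N\le e^{t^2/(2\lambda_2)}\,e^{o(\Theta)}\int_{B^c}e^{-c\Theta\|x-\gamma\|^2}dx=o(1)\,e^{t^2/(2\lambda_2)}.$$

Thus $\Lambda_N(t):=\log\int e^{tG}dP_N\le\frac{t^2}{2\lambda_2}+o(1)$, uniformly in $t$ and $F$.

It remains to remove the error term. Take any sequence of such functions $F$, and let $0<\lambda_3<\lambda_2$. Along a subsequence $G$ converges in law, and $\Lambda_N\to\Lambda$ in $C^2_{\rm loc}$ with $\Lambda(t)\le t^2/(2\lambda_2)$. Hence $\Lambda'(0)=0$ and $\Lambda''(0)\le1/\lambda_2$. So $\Lambda_N'(0)\to0$, and eventually $\Lambda_N''\le1/\lambda_3$ on a fixed interval $[-t_0,t_0]$. It follows that for large $N$,

$$\Lambda_N(t)-t\Lambda_N'(0)\le\frac{t^2}{2\lambda_3}\qquad\text{for all }t.$$

For $|t|\le t_0$ this is Taylor's formula. For $|t|\ge t_0$ it follows from the uniform bound on $\Lambda_N$.

Therefore $\liminf\tau_N\ge\lambda_T$ under (R). If (R) fails, then $\lambda_T=0$. In both cases, Proposition 3.1 gives $\tau_N\to\lambda_T$. ∎

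## 7. A discrete gradient inequality

Put $I_N=\|D\mathcal E_N\|^2$, and consider the property

$$2\lambda\,\mathcal E_N\le I_N+o(1)\quad\text{uniformly on }\mathcal C_N.\tag{G$_\lambda$}$$

It implies the same property for every smaller positive $\lambda$.

**Lemma 7.1.** *Let $0\le\lambda<\ell$. Then $I_N-2\lambda\mathcal E_N\ge-C$. If this quantity is bounded above along a sequence $x^N$, then the measures $\mu_{x^N}$ are tight. Along any subsequence with weak limit $\mu$, we have $I(\mu)<\infty$ and*

$$\liminf\,(I_N-2\lambda\mathcal E_N)(x^N)\ge I(\mu)-2\lambda\mathcal E(\mu).$$

*Proof.* Let $h_i=\frac2N\sum_{j\ne i}(x_i-x_j)^{-1}$, so that $(D\mathcal E_N)_i=V'(x_i)-h_i$. Put

$$\Phi_N=\|h\|^2=\frac4{N^3}\sum_{i\ne j}\frac1{(x_i-x_j)^2},\quad A_N=\frac1{N^2}\sum_{i\ne j}V'[x_i,x_j],\quad\Sigma_N=\frac1{N^2}\sum_{i\ne j}\log|x_i-x_j|.$$

In the formula for $\Phi_N$, the terms with three distinct indices cancel. Expanding the square,

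$$I_N-2\lambda\mathcal E_N=\int(V'^2-2\lambda V)\,d\mu_x-2A_N+\Phi_N+2\lambda\Sigma_N+2\lambda E_*.\tag{7.1}$$

We first control close pairs. Partition the line into cells of length $2s$. A cell containing $n\ge2$ points contributes at least $(n-1)^3/(2s)^2\ge n^3/(32s^2)$ to $\sum(x_i-x_j)^{-2}$. Summing over such cells,

$$\sum n^2\le\Big(N\sum n^3\Big)^{1/2}\le CsN^2\sqrt{\Phi_N}.$$

Using two partitions shifted by $s$, we see that at most $CsN^2\sqrt{\Phi_N}$ pairs $i\ne j$ have $|x_i-x_j|<s$. Integrating against $ds/s$ gives, for $0<r\le1$,

$$\Sigma_N\ge\iint\log\max(|y-z|,r)\,d\mu_xd\mu_x-Cr\sqrt{\Phi_N}.\tag{7.2}$$

By (2.2) and (7.2), the quantity (7.1) is at least $c(\int V'^2d\mu_x+\Phi_N)-C$. This proves the lower bound and tightness.

Now pass to the limit term by term in (7.1).

- The first term is lower semicontinuous, because $V'^2-2\lambda V$ is bounded below.
- We have $A_N\to\iint V'[y,z]\,d\mu\,d\mu$, by (2.2) and uniform integrability.
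- For $\xi\in C_c^1$ we have $\Phi_N\ge\frac2{N^2}\sum_{i\ne j}\xi[x_i,x_j]-\int\xi^2d\mu_x$. Hence $\liminf\Phi_N\ge\Phi(\mu)$.
- By (7.2), $\liminf\Sigma_N\ge\iint\log|y-z|\,d\mu\,d\mu$.

By Lemma 2.2(a), $I(\mu)$ is finite and the limiting terms add up to $I(\mu)-2\lambda\mathcal E(\mu)$. ∎

**Proposition 7.2.** *The three conditions*

$$0<\lambda\le\lambda_Q,\qquad U'^2\ge2\lambda U\ \text{ off }S,\qquad(\mathrm G_\lambda)\tag{7.3}$$

*hold for every $\lambda\in(0,\lambda_{LS})$. Under (L), they hold for some $\lambda>0$.*

*Proof.* The first claim follows from Proposition 4.1 and Lemma 7.1.

Assume (L). The ratio $U'^2/(2U)$ is positive off $S$. It tends to $+\infty$ at the edges and to $\ell_\pm$ at infinity, so it has a positive lower bound.

Lemma 5.3 and Proposition 5.2 now give a map $T$ with $T'\le1$, and constants $c,\delta>0$, such that $\operatorname{Hess}(\mathcal E_N\circ T)\ge c$ on $\{\|y-\gamma\|<\delta\}$. Note that $T\gamma=\gamma$. For $x=Ty$ with $y$ in this ball, strong convexity gives

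$$\mathcal E_N(x)\le\mathcal E_N(\gamma)+\frac1{2c}\|D(\mathcal E_N\circ T)(y)\|^2\le o(1)+\frac1{2c}I_N(x).\tag{7.4}$$

Suppose $I_N(x^N)\to0$. By Lemma 7.1 with $\lambda=0$, every weak limit point is stationary, hence equals $\mu_V$. The same lemma with a positive $\lambda$ then gives $\mathcal E_N(x^N)\to0$. So $\|x^N-\gamma\|\to0$ by Lemma 2.1(c).

Since $T^{-1}$ is Lipschitz, there is therefore $\epsilon>0$ such that (7.4) applies whenever $I_N\le\epsilon$ and $N$ is large. When $I_N\ge\epsilon$, Lemma 7.1 gives $\mathcal E_N\le C(1+I_N)\le C'I_N$. This proves $(\mathrm G_\lambda)$ for small $\lambda$. ∎

## 8. The log-Sobolev inequality

**Proposition 8.1.** *Assume $(\mathrm G_\lambda)$ and let $0<\lambda'<\lambda$. Then*

$$\operatorname{Ent}(f^2)\le\frac1{\lambda'}\mathcal D(f)+o(\Theta)\int f^2dP_N.\tag{8.1}$$

*Proof.* Normalize $\int f^2dP_N=1$. Fix $0<t<1/K$ and put $\kappa=1-Kt$.

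*The proximal vector field.* For $x\in\mathbb R^N$, let $p=p(x)$ minimize $\mathcal E_N(p)+\|x-p\|^2/(2t)$ over $\mathcal C_N$. This function is strongly convex and tends to $+\infty$ at the boundary, so the minimizer exists and is unique. Put

$$X(x)=\frac{x-p}t=D\mathcal E_N(p).$$

The map $p=(\mathrm{id}+tD\mathcal E_N)^{-1}$ is $C^1$. Its Jacobian is symmetric, with eigenvalues in $(0,1/\kappa]$. Hence $X$ is Lipschitz and $\operatorname{div}X\le N/t$. For $x\in\mathcal C_N$, the bound $\operatorname{Hess}\mathcal E_N\ge-K$ on the segment $[p,x]$ gives $\langle D\mathcal E_N(x),X\rangle\ge\kappa\|X\|^2$.

Since $\beta>0$, the density of $P_N$ extended by zero lies in $W^{1,1}(\mathbb R^N)$, also with polynomial weights. So we may integrate by parts without boundary terms. With $J=\int\|X\|^2f^2dP_N$,

$$\kappa\Theta J\le\int\big(f^2\operatorname{div}X+2f\langle Df,X\rangle\big)dP_N\le\frac Nt+\sqrt{2\Theta J\,\mathcal D(f)}.$$

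By Young's inequality,

$$\frac{\Theta J}2\le\frac{\mathcal D(f)}{\kappa^2}+\frac N{t\kappa}.\tag{8.2}$$

*Splitting the entropy.* Let $x\sim P_N$ and $Y=x+\sqrt{t/\Theta}\,Z$, where $Z$ is an independent standard Gaussian vector for $\|\cdot\|$. Then

$$\operatorname{Ent}(f^2)=\mathbb E\big[\operatorname{Ent}(f^2\mid Y)\big]+\mathbb E\big[f^2(x)\log\mathbb E(f^2\mid Y)\big].$$

Given $Y$, the law of $x$ has a potential with Hessian at least $\Theta\kappa/t$. By Bakry–Émery, the first term is at most $\frac t\kappa\mathcal D(f)$.

For the second term, note that $\mathbb E(f^2\mid Y)\le1/G(Y)$, where

$$G(y)=\int e^{-\Theta\|x'-y\|^2/(2t)}P_N(dx').$$

Restrict this integral to $x'\in p(x)+\Delta_N$. There $\|x'-Y\|\le t\|X(x)\|+\|Y-x\|+1/N$. Lemma 2.1(d) and (e), with $(\mathrm G_\lambda)$ at the point $p(x)$, give

$$-\frac1\Theta\log G(Y)\le\Big(\frac{1+C/N}{2\lambda}+t\Big)\|X(x)\|^2+\frac1t\Big(\|Y-x\|+\frac1N\Big)^2+o(1).$$

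The vector $Y-x$ is independent of $x$, and $\mathbb E\|Y-x\|^2=tN/\Theta\to0$. Using (8.2), we conclude that

$$\operatorname{Ent}(f^2)\le\Big[\frac t\kappa+\frac1{\kappa^2}\Big(\frac{1+C/N}\lambda+2t\Big)\Big]\mathcal D(f)+o(\Theta).$$

Choosing $t$ small proves (8.1). ∎

**Proposition 8.2.** *If (R) and (7.3) hold, then $\liminf\lambda_N\ge\lambda$.*

*Proof.* Fix $0<\lambda'<\lambda$. Apply Lemma 5.3 and Proposition 5.2, with constants between $\lambda'$ and $\lambda$, to obtain $T$ and $\delta$. Put

$$\Omega_s=\{x\in\mathcal C_N:\|T^{-1}x-\gamma\|<s\}.$$

For $s\le\delta$, the measure $P_N(\cdot\mid\Omega_s)$ is the image under the contraction $T$ of a measure on a convex set. That measure has density proportional to $e^{-\Theta\mathcal E_N(Ty)}\prod T'(y_i)$. The Hessian of $\sum\log T'(y_i)$ is $O(N)=o(\Theta)$. So Bakry–Émery gives, for large $N$ and all $0<s\le\delta$,

$$P_N(\Omega_s)\operatorname{Ent}_{P_N(\cdot\mid\Omega_s)}(f^2)\le\frac1{\lambda'}\mathcal D_{\Omega_s}(f).\tag{8.3}$$

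Let $\mathcal B=\mathcal C_N\setminus\Omega_{\delta/2}$. By (2.4), $P_N(\mathcal B)\le e^{-c\Theta}$. All integrals below are against $P_N$.

*Case 1: $\int_{\mathcal B}f^2\ge\frac14\int f^2$.* The entropy inequality gives $c\Theta\int_{\mathcal B}f^2\le\operatorname{Ent}(f^2)+\log2\int f^2$. The defect in (8.1) can therefore be absorbed, and

$$\int f^2\le\frac C\Theta\operatorname{Ent}(f^2),\qquad\operatorname{Ent}(f^2)\le\frac{1+o(1)}{\lambda'}\mathcal D(f).\tag{8.4}$$

*Case 2: $\int_{\mathcal B}f^2<\frac14\int f^2$.* We may assume $f\ge0$. Fix an integer $M$ and cut $[\delta/2,\delta]$ into $M$ equal intervals. For one of them, say $[s',s]$, the shell $A=\Omega_s\setminus\Omega_{s'}$ satisfies $\mathcal D_A(f)\le\mathcal D(f)/M$.

Normalize $f$ so that $f^2$ has conditional mean $1$ on $\Omega_s$. Then $\int_{\mathcal B}f^2\le1/3$. Let $\phi(u)=u^2\log u^2-u^2+1$. We have $\operatorname{Ent}(f^2)\le\int\phi(f)$. Moreover, for $u\ge0$ and $\epsilon>0$,

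$$(u-1)^2\le\phi(u)\le(1+\epsilon)(u-1)^2\log_+\!\big((u-1)^2\big)+C_\epsilon(u-1)^2.$$

By (8.3),

$$\int_{\Omega_s}(f-1)^2\le\int_{\Omega_s}\phi(f)\le\frac1{\lambda'}\mathcal D_{\Omega_s}(f).\tag{8.5}$$

Let $0\le\chi\le1$ vanish on $\Omega_{s'}$, equal $1$ off $\Omega_s$, and have Lipschitz constant at most $CM$. Put $g=\chi(f-1)$. This function is supported in $\mathcal B$, so (8.4) applies to it.

Also $\int g^2\le\int_{\mathcal B}(f^2+1)\le1$ for large $N$. This implies $\int g^2\log_+g^2\le\operatorname{Ent}(g^2)+\int g^2$. Hence

$$\int_{\Omega_s^c}\phi(f)\le(1+\epsilon)\operatorname{Ent}(g^2)+C_\epsilon'\int g^2\le\frac{1+\epsilon+o(1)}{\lambda'}\mathcal D(g).\tag{8.6}$$

Finally, by the choice of $A$ and (8.5),

$$\mathcal D(g)\le\mathcal D_{\Omega_s^c}(f)+2\mathcal D_A(f)+\frac{CM^2}\Theta\int_A(f-1)^2\le\mathcal D_{\Omega_s^c}(f)+\Big(\frac2M+o(1)\Big)\mathcal D(f).$$

Adding (8.5) and (8.6) gives

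$$\operatorname{Ent}(f^2)\le\frac{(1+\epsilon)(1+2/M)+o(1)}{\lambda'}\,\mathcal D(f).$$

This bound holds in both cases. Let $N\to\infty$, and then let $M\to\infty$, $\epsilon\to0$ and $\lambda'\uparrow\lambda$. ∎

**End of the proofs of Theorems 1 and 2.** If (L) holds, Propositions 7.2 and 8.2 give $\liminf\lambda_N>0$. Then $\lambda_{LS}>0$ by Proposition 3.1. The converse is Proposition 4.1(b).

If $\lambda_{LS}>0$, then (R) holds, and Propositions 7.2 and 8.2 give $\liminf\lambda_N\ge\lambda_{LS}$. This bound is trivial if $\lambda_{LS}=0$. Proposition 3.1 gives the matching upper bound. ∎

## 9. Matrix models: proof of Theorem 3

Norms in this section are Euclidean or Hilbert–Schmidt. The ordered spectrum is a $1$-Lipschitz function of the matrix and has law $P_N$. So the two matrix inequalities imply (L) and (R) respectively, by Theorems 1 and 2.

For the converses, write $M=O\operatorname{diag}(x)O^*$, with $x\sim P_N$ and $O$ an independent Haar orthogonal or unitary matrix. Functions of $M$ are unchanged when a column of $O$ is multiplied by a scalar of modulus one. We may therefore use the log-Sobolev inequality on $SO(n)$ and $SU(n)$, whose constant is $O(1/n)$ [AGZ, §4.4].

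Assume (R) and choose $R$ with $S\subset(-R,R)$. Let $\hat x$ be $x$ with each coordinate clipped to $[-R,R]$. The $1$-Lipschitz function $|x-\hat x|$ vanishes with probability tending to $1$. By Theorems 1 and 2,

$$P_N(|x-\hat x|\ge t)\le Ce^{-cNt^2}.\tag{9.1}$$

Put $\Xi=N\sum x_i^2\mathbf 1_{|x_i|>2R}$. Then $\Xi\le4N|x-\hat x|^2$, and $\Xi=0$ with probability tending to $1$. Hence, for a sufficiently small $c>0$,

$$\mathbb Ee^{c\,\Xi}\to1.\tag{9.2}$$

**Concentration.** Let $F$ be $1$-Lipschitz. The function $F(O\operatorname{diag}(\hat x)O^*)$ is $1$-Lipschitz in $x$ and $2R$-Lipschitz in $O$. It is therefore sub-Gaussian with variance parameter $C/N$. It differs from $F(M)$ by at most $|x-\hat x|$. With (9.1), this proves part 2.

**Log-Sobolev inequality.** Assume (L), and write $F(x,O)=f(M)$. Let $\nabla_{ij}F$ collect the derivatives along $O\mapsto Oe^{tA}$, where $A$ runs over an orthonormal basis of the skew-adjoint matrices supported on the entries $(i,j)$ and $(j,i)$. Then

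$$|\nabla f|^2=|\nabla_xF|^2+\sum_{i<j}\frac{|\nabla_{ij}F|^2}{(x_i-x_j)^2}.\tag{9.3}$$

We claim that for each fixed $x$,

$$\operatorname{Ent}_O(F^2)\le\frac CN\mathbb E_O|\nabla f|^2+C\,\Xi(x)\,\mathbb E_OF^2.\tag{9.4}$$

Relabel so that $|x_1|\ge\dots\ge|x_N|$. Let $k$ be the number of indices with $|x_i|>2R$, and put $w_i=\max(|x_i|,2R)$. Then $|x_i-x_j|\le2w_i$ for $j>i$.

Reveal the columns $u_1,u_2,\dots$ of $O$ in order, and set $F_i=\mathbb E(F^2\mid u_1,\dots,u_i)^{1/2}$. For $i<N$, given the earlier columns, $u_i$ is uniform on a unit sphere of dimension at least one. On such a sphere the HWI inequality [OV], [Vi, Corollary 20.13], with nonnegative curvature and diameter $\pi$, gives

$$\operatorname{Ent}(g^2)\le2\pi\|g\|_2\|\nabla g\|_2\le\frac{\|\nabla g\|_2^2}{Nw_i^2}+\pi^2Nw_i^2\|g\|_2^2.$$

Differentiate $F_i^2$ along plane rotations that move $u_i$ and fix the earlier columns. By Cauchy–Schwarz,

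$$|\nabla_{u_i}F_i|^2\le2\,\mathbb E\Big(\sum_{j>i}|\nabla_{ij}F|^2\,\Big|\,u_1,\dots,u_i\Big).$$

So the $i$-th term in the chain rule for entropy is at most

$$\frac8N\,\mathbb E_O\sum_{j>i}\frac{|\nabla_{ij}F|^2}{(x_i-x_j)^2}+\pi^2Nw_i^2\,\mathbb E_OF^2.$$

If $k\le N/2$, use this for $i\le k$. For the remaining columns use the group inequality in dimension $N-k$; the corresponding eigenvalue differences are at most $4R$. If $k>N/2$, use the bound for all $i<N$, noting that $F_{N-1}=|F|$ and $N\sum w_i^2\le2\Xi$. In both cases (9.4) follows.

Let $\bar F=(\mathbb E_OF^2)^{1/2}$. Theorems 1 and 2, with (9.3), give $\operatorname{Ent}_{P_N}(\bar F^2)\le\frac CN\mathbb E|\nabla f|^2$. The entropy inequality and (9.2) give

$$\mathbb E(\Xi\bar F^2)\le C\operatorname{Ent}_{P_N}(\bar F^2)+o(1)\,\mathbb Ef^2.$$

Since $\operatorname{Ent}(f^2)=\operatorname{Ent}_{P_N}(\bar F^2)+\mathbb E\operatorname{Ent}_O(F^2)$, we obtain

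$$\operatorname{Ent}(f^2)\le\frac CN\mathbb E|\nabla f|^2+o(1)\,\mathbb Ef^2.\tag{9.5}$$

Apply (9.5) to $g=(f-m)_\pm$, where $m$ is a median of $f$. These functions satisfy $\operatorname{Ent}(g^2)\ge\log2\cdot\mathbb Eg^2$, so $\operatorname{Var}f\le\frac CN\mathbb E|\nabla f|^2$. Rothaus' inequality [BGL],

$$\operatorname{Ent}(f^2)\le\operatorname{Ent}\big((f-\mathbb Ef)^2\big)+2\operatorname{Var}f,$$

now removes the defect in (9.5). ∎

## 10. The quartic potential

The following criterion makes (L) easier to check.

**Lemma 10.1.** *Condition (L) holds if and only if, for every stationary $\mu$, the function $q_\mu$ has exactly two real zeros and both are simple.*

*Proof.* Necessity follows from (2.6).

Conversely, let $\mu$ be stationary, and let $a<b$ be the zeros of $q_\mu$. By (2.6), $\mu$ has a density of the form required in (R). The $C^1$ function $V-2\int\log|\cdot-y|\,\mu(dy)$ is constant on $[a,b]$, has no critical point outside, and tends to $+\infty$. It therefore increases strictly away from $[a,b]$. So $\mu$ satisfies the Euler–Lagrange conditions and equals $\mu_V$, and (L) holds. ∎

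**Proof of Corollary 4.** As in [DGM], we count zeros. For a stationary $\mu$ with moments $m_1,m_2$,

$$-q_\mu=x^6+2cx^4+(c^2-4)x^2-4m_1x-4(m_2+c),$$

$$-q_\mu''=30x^4+24cx^2+2(c^2-4).$$

The second polynomial can have only real zeros only if $c\le0$ and $c^2\ge4$. So for $c>-2$, Rolle's theorem shows that $q_\mu$ has a nonreal zero.

By (2.7), $-q_\mu=(2G-V')^2$ on $\mathbb C\setminus\mathbb R$, so nonreal zeros have even multiplicity. They come in conjugate pairs, so there are at least four of them counted with multiplicity. Since $q_\mu$ is positive somewhere and tends to $-\infty$, it has exactly two real zeros, both simple. Lemma 10.1 gives (L).

For $c\le-2$, the equilibrium density is the classical $\frac{|x|}{2\pi}\sqrt{(4-(x^2+c)^2)_+}$; see [DGM]. It vanishes at the interior point $0$ when $c=-2$, and has disconnected support when $c<-2$. So (R) fails. ∎
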